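# A monotone counterexample to the positive rates conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a translation-invariant, finite-range, monotone probabilistic cellular automaton on $\{0,1\}^{\mathbb Z}$ that has positive rates and is not ergodic. Its transition probabilities can be taken arbitrarily close to $1/2$, and non-ergodicity survives all sufficiently small perturbations of them.

## 1. Introduction

A probabilistic cellular automaton (PCA) on $\{0,1\}^{\mathbb Z}$ is specified by a function $p:\{0,1\}^{\mathbb Z}\to[0,1]$ that is *local*, meaning that it depends on finitely many coordinates. Given $\eta_{t-1}$, the spins $\eta_t(x)$ are independent and equal $1$ with probability $p(\theta_x\eta_{t-1})$, where $\theta_x$ is the shift. The PCA has *positive rates* if $0<p<1$, and is *monotone* (attractive) if $p$ is increasing. It is *ergodic* if it converges to the same law from every initial state.

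The positive rates conjecture asserted that positive rates imply ergodicity in one dimension. Gács refuted it [3, 4] with non-monotone automata on very large alphabets. Later examples such as [11] use his theorem as a black box.

For monotone systems, the known results point the other way. Gray proved ergodicity for attractive nearest-neighbour spin systems in continuous time [8], and treated monotone nearest-neighbour binary rules with small noise in discrete time [9]. By Toom's criterion [13], no monotone binary rule on $\mathbb Z$ erodes islands of both symbols; see [5], and [6] for larger ordered alphabets. Further classes were recently shown to be ergodic in [7, 10]. To our knowledge, it has remained open whether monotonicity and positive rates imply ergodicity for arbitrary finite range. We show that they do not.

**Theorem.** *For every $\delta_0>0$ there are $\delta\in(0,\delta_0)$, an increasing local function $f:\{0,1\}^{\mathbb Z}\to\{-1,1\}$ and a local event $\mathcal E$ with the following property. For every PCA such that*
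$$\left|p-\tfrac12-\delta f\right|\le \delta/2, \tag{1}$$
*the processes $\eta^0,\eta^1$ started from all zeros and all ones satisfy, at all times,*
$$\mathbb P(\eta^0_t\in\mathcal E)\le \tfrac1{10},\qquad \mathbb P(\eta^1_t\in\mathcal E)\ge\tfrac9{10}.$$
*In particular, the monotone positive-rate PCA $p=\frac12+\delta f$ has two distinct translation-invariant stationary measures.*

The proof does not use Gács's theorem, so it is also a new disproof of the original conjecture. It concerns discrete time, and we make no claim about attractive systems in continuous time.

**Method.** Our multiscale estimate resembles the scheme used by Baldasso, Hilário, Kious and Teixeira [1] for weakly coupled random walks in dynamic environments. They read a monotone graphical construction as a percolation problem on anisotropic space-time boxes, replace the environment by finite-range approximants, and bootstrap a polynomial estimate from scale to scale. Our randomly placed leaves also resemble their confetti, or dead leaves, environment. We do not use their Russo–Seymour–Welsh inequality: the estimate we bootstrap is that leaves cover a box without colliding.

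As in the work of Kurdyumov and Gács (see [3–5]), the automaton simulates a tower of increasingly reliable systems. We use a fixed-point construction with growing scales as in [2], and majority voting as in [12].

The new point is that the geometry of the tower is never repaired. Each level runs on randomly placed leaves of finite lifetime, generated from the noise. We construct networks $\Phi_k,\Psi_k$ such that each object in the list
$$\text{PCA},\quad \Phi_0,\quad \Psi_0,\quad \Phi_1,\quad \Psi_1,\quad\dots$$
simulates the next. The network $\Phi_k$ is a fault-correcting version of $\Psi_k$, and $\Psi_k$ runs $\Phi_{k+1}$ on leaves.

## 2. Scales, words and networks

### 2.1 Scales

Fix $\varepsilon=10^{-4}$ and a large integer $n$. For $k\ge0$ put
$$N_k=2^{\,n2^{k/4}},\qquad \rho_k=N_k^{-1-3\varepsilon},$$
so that $\rho_{k+4}=\rho_k^2$. When the *level* $k$ is fixed, we omit it and use a prime for level $k+1$. All estimates hold for large $n$, and $o(1)$ tends to $0$ as $n\to\infty$ uniformly in $k$.

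Let $m,H,w$ be the least powers of two that are at least $2^{\sqrt{\log_2N}}$, $N^{2\varepsilon}$, $N^{0.03}$ respectively. Thus $m=N^{o(1)}$, while $m$ exceeds any fixed power of $\log N$. Put
$$J=m^4,\quad \beta=m^5H,\quad \sigma=m^9H,\quad E=m^{10}H,\quad G=m^{12}H,\quad R=m^{13}H .$$

The units of space and time are $(\ell_0,\tau_0)=(N_0,1/J_0)$ and
$$(\ell',\tau')=(QR\,\ell,\;TR\,\tau),\qquad T=4J'Q,$$
where $Q$ is the power of two for which $N'\le\ell'\tau'<4N'$. Then
$$Q=N^{\alpha-2\varepsilon+o(1)},\qquad \alpha=(2^{1/4}-1)/2=0.0946\ldots$$

In the level-$k$ coordinates $(x/\ell,t/\tau)$, space-time $\mathbb Z^2$ becomes a lattice $\mathbb L$. Put
$$\mathbb I=\mathbb L\cap\mathbb Z^2,\qquad W=\mathbb L\cap[0,1)^2,\qquad K=\mathbb L\cap(-1,1)^2 .$$
Then $\mathbb L=\mathbb I+W$, and $|W|$ is a power of two.

Distances are measured in the sup norm of these coordinates, and $B(A,r)$ is the closed $r$-neighbourhood of a point or set $A$. We write $\operatorname{dbl}A$ for the set of *double points* of $A$: those within distance $2$ of another point of $A$. The symbols $B'$, $\operatorname{dbl}'$ and $\|\cdot\|'$ refer to level $k+1$. A ball of radius $10R$ contains at most $N^2$ points and has primed diameter $o(1)$.

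### 2.2 Words

The *code* $\bar s$ of a binary string $s$ replaces $0$ by $01$ and $1$ by $10$. A *word* is any binary string of the same length as a code. Words are ordered coordinatewise, and $\mathbf 0$ is the zero word.

By De Morgan's laws, a Boolean circuit for a partial function $\phi$ gives a monotone circuit $[\phi]$ with these properties:

- On codes, it returns the code of the value of $\phi$, or $\mathbf 0$ if that value is undefined.
- It returns $\mathbf 0$ if one of the pairs in some argument is $00$.

Our monotone circuits are layered, and use constants and binary AND and OR.

Identify $W$ with the set of all strings of length $\log_2|W|$. Put
$$W_i=\{v\in W:\bar v_i=1\},\qquad \langle A\rangle_e=\bigvee_{y\in A\cap(e+W)}\overline{y-e}.$$
If $A\supset e+W$, then $\langle A\rangle_e$ is the all-one word.

### 2.3 Networks

A *network* has finitely many nodes, each an *input* or a *gate*. Cycles are allowed. A state $X$ assigns a set $X_a\subset\mathbb L$ to each node $a$. Some gates are marked as outputs, and $O(X)$ is the union of their sets.

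A gate has *arguments* $A=X_b+d$, where $b$ is a node and $d\in\mathbb I$. Its *exact value* $\Gamma_a(X)$ is one of the following:

- A union of at most two arguments. A union of one argument is a *copy*.
- An intersection of two arguments.
- A *filter*
$$\big\{z\in A_0:\ C(\mathbf 1\{z\in A_1+W_{i_1}\},\dots,\mathbf 1\{z\in A_q+W_{i_q}\})=1\big\},$$
where $C$ is a monotone circuit. We call $A_0$ the *anchor* and the indicators *probes*.

A network also has a radius $\omega$. An argument is *blurred at $z$* if it has a double point in $B(z,\omega)$. To decide whether $z$ belongs to the *upper value* $\Gamma_a^+(X)$, replace the arguments blurred at $z$ by $\mathbb L$ and evaluate the gate at $z$. There is one exception: if an anchor is blurred at $z$, then $z\in\Gamma_a^+(X)$. Both values are increasing in $X$, and $\Gamma_a\subset\Gamma_a^+$.

We use two kinds of network.

| | displacements | filters | $\omega$ |
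|---|---|---|---|
| *short* | $-3J\le d_1\le3J,\ \ J\le d_2<2J$ | $q=1$, $C$ the identity | $3$ |
| *long* | $-R\le d_1\le R,\ \ R\le d_2\le 2R$ | depth less than $H$ | $E$ |

Let $D\subset\mathbb L$. A state is an *upper solution*, respectively a *lower solution*, *with faults $D$* if every gate satisfies
$$X_a\supset\Gamma_a^+(X)\cup D,\qquad\text{respectively}\qquad X_a\subset\Gamma_a(X)\setminus D, \tag{2}$$
within the half-plane $t\ge0$. When constructing solutions, we call a gate *computed* if its set is defined by equality in (2) on the whole plane. Computed gates will never form a cycle.

A *report* at $e$ about an argument $A=X_b+d$ is a word of one of the forms
$$\overline{y-e}\quad\big(y\in A\cap(e+K)\big),\qquad\quad \operatorname{sh}_{\tilde e+d-e}\langle X_b\rangle_{\tilde e}\quad\big(\|\tilde e+d-e\|<2\big).$$
Here $\operatorname{sh}_v$ is the monotone circuit of the partial map $u\mapsto u+v$ from $W$ to $K$.

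**Lemma 1.** *Each gate $a$ of a short network, with arguments $A_1,A_2$, has a monotone circuit $\operatorname{ev}_a(I_1,I_2)$ such that:*

*(a) If, for each $i$, either $A_i\supset e+W$ or $I_i$ is at most an OR of reports at $e$ about $A_i$, then $\operatorname{ev}_a(I_1,I_2)\le\langle\Gamma_a^+(X)\rangle_e$.*

*(b) If $I_i\ge\overline{y-e}$ for all $i$ and all $y\in A_i\cap(e+K)$, then $\operatorname{ev}_a(I_1,I_2)\ge\langle\Gamma_a(X)\rangle_e$.*

*(c) If $y\in A\cap(e+K)$ and $y-d\in\tilde e+W$, then $\tilde e$ gives a report that is at least $\overline{y-e}$.*

*Proof.* Let $\operatorname{cut}:K\to W$ be the identity on $W$ and undefined elsewhere. For a union use $[\operatorname{cut}](I_1)\vee[\operatorname{cut}](I_2)$, a missing argument contributing $\mathbf 0$. For an intersection use $[\operatorname{cut}](I_1\wedge I_2)$. For a filter with anchor $A_1$ and probe set $W_i$, multiply $[\operatorname{cut}](I_1)$ by a monotone bit that equals $\mathbf 1\{v_1-v_2\in W_i\}$ on $(\bar v_1,\bar v_2)$ and vanishes if $I_2=\mathbf 0$.

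Parts (b) and (c) follow from monotonicity. For (b), note that each point of $\Gamma_a(X)\cap(e+W)$ is witnessed by at most one point from each $A_i\cap(e+K)$.

For (a), call an argument *lost* if it has two points in $e+K$, or in some $\tilde e+d+W$ with $\|\tilde e+d-e\|<2$. A lost argument is blurred throughout $e+W$. For any other argument, $I_i$ is $\mathbf 0$ or at most the code of its only point in $e+K$. This proves (a) if no argument is lost.

If an anchor, an argument of a union, or both arguments are lost, then $\Gamma^+_a(X)\supset e+W$. In the remaining cases, $\operatorname{ev}_a$ is at most $[\operatorname{cut}]$ of the word of the argument that is not lost. That argument's point in $e+W$, if there is one, belongs to $\Gamma_a^+(X)$. ∎

## 3. Correcting faults

Given a long network $\Psi$, we build a short network $\Phi$ at the same level. Put $h_i=(iE,0)$ for $0\le i\le4m$. Each node $a$ of $\Psi$ has replicas $(a,i)$, intended to carry $X_a+h_i$. The replicas of inputs are the inputs of $\Phi$. Its outputs are the nodes $(a,0)$ with $a$ an output.

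For a gate $a$, the replica $(a,j)$ is the last node of the following arrangement.

1. For every argument $X_b+d$ and every $i$, a chain of $\lfloor d_2/J\rfloor-2H$ copies starts from $(b,i)$. Its total displacement is $v_i-(0,2HJ)$, where $v_i=d+h_j-h_i$. The horizontal displacement is spread evenly along the chain, up to rounding. All time steps equal $J$, except that the first absorbs the remainder.
2. For every argument, $H$ layers compute the majority of its $4m+1$ chains. They perform odd–even transposition sorting with unions and intersections, padded by copies.
3. A further $H$ layers apply the gate. A union or intersection is applied in the last layer, after copies. For a filter, the first layer intersects each probe with the anchor, and the later layers evaluate $C$. The anchor represents the constant $1$, and an empty union represents $0$.

All displacements in steps 2 and 3 are $(0,J)$.

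For $D\subset\mathbb L$, let $F(D)$ be the set of $z$ such that $D\cap B(z,3R)$ contains $m+1$ points at mutual distances greater than $10\beta$.

**Lemma 2.** *If $X$ is an upper (lower) solution of $\Psi$ with faults $F(D)$, then $\Phi$ has an upper (lower) solution $Y$ with faults $D$ and inputs $X_a+h_i$, such that $O(Y)=O(X)$ outside $B(D,\sigma)$.*

*Proof.* For a gate $a$, let $Y_{(a,j)}$ be $(X_a+h_j)\cup B(D,\sigma)$ in the upper case and $(X_a+h_j)\setminus B(D,\sigma)$ in the lower case. All other gates are computed. It suffices to check (2) for $(a,j)$ at points $y=z+h_j$ of the half-plane with $z\notin F(D)$ and $y\notin B(D,\sigma)$. Then $D\cap B(z,3R)$ is covered by at most $m$ balls of radius $10\beta$ centred in $D$.

Fix an argument $A=X_b+d$. The value of a short gate at a point depends on its arguments only within distance $5$. Going back a time $\lambda d_2$ takes at most $2\lambda R/J=2\lambda\sigma$ gates. Hence every point that influences $y$ through chain $i$ lies in the tube
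$$\bigcup_{0\le\lambda\le1}B(y-\lambda v_i,\ \beta+10\lambda\sigma)\subset B(z,3R).$$
Moreover, $Y_{(b,i)}$ is read only in $B(z-d+h_i,10\sigma)$.

Suppose a covering ball meets two different tubes, at parameters $\lambda\ge\tilde\lambda$. Put $r=22\beta+20\lambda\sigma$. The time coordinates give $(\lambda-\tilde\lambda)R\le r$. The space coordinates then give
$$\lambda E\le r+2R(\lambda-\tilde\lambda)\le3r.$$
So $\lambda\le100m^{-5}$, and the centre of the ball is within $2R\lambda+r<\sigma$ of $y$, a contradiction.

Thus at most $m$ tubes meet $D$. Since $E=m\sigma$, at most $m$ of the balls $B(z-d+h_i,10\sigma)$ meet $B(D,\sigma)$. So at least $2m+1$ chains read $X_b+h_i$ and meet no fault. Call these chains *good*. No fault affects steps 2 and 3, which take place within $\sigma$ of $y$.

In the lower case, the good chains deliver the appropriate translate of $A$ at all relevant points. So does the majority, and step 3 evaluates $\Gamma_a(X)$ at $z$, as required.

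In the upper case, we may assume that no anchor is blurred at $z$, since otherwise $z\in X_a$. By monotonicity we may replace by $\mathbb L$ the ends of all chains that are not good, and of all chains whose argument is blurred at $z$. By locality we may replace each other argument $A$ by $A\cap B(z,E/2)$, which has no double points.

Up to translation, every sorting node for such an argument now carries $A$ or $\mathbb L$, and the majority carries $A$. Step 3 creates no further blurring: its intermediate results are copies of these sets or subsets of the anchor. Hence if $y\in\Gamma^+_{(a,j)}(Y)$, then $z\in\Gamma_a^+(X)$, and so $z\in X_a$. ∎

## 4. Running the next level on leaves

Let $\mathcal J_k=\{k+1,\dots,4k+32\}$. Let $\Phi'$ be a short network of level $k+1$ with inputs $(j,i)$, for $j\in\mathcal J_{k+1}$ and $0\le i\le4m'$. Assume that its nodes are numbered below $wQ$, and that a fixed program prints the description of any gate in time $m'$. Unused numbers stand for empty unions.

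We build a long network $\Psi$ of level $k$ with inputs $j\in\mathcal J_k$.

### 4.1 Construction

**Markers.** The inputs of $\Psi$ are called *markers*. For $4k+29\le j\le4k+32$, add a new marker $j+4$, the gate
$$(X_j+(0,R))\cap(X_j+(R,R)). \tag{3}$$
Marker $k+1$ is used at this level, and the others are passed to the next.

**Leaves.** An *address* is an integer point $u\in[0,H'Q)\times[0,H'T)$. Its *track* is $(\lfloor u_1/Q\rfloor,\lfloor u_2/T\rfloor)$. The *leaf* with centre $c$ has one *site* for each address $u$, at position
$$c+R\big(u-(H'Q/2,H'T/2)\big).$$
In primed units, a leaf spans a square of side $H'$ and each track spans a unit square.

Leaves belong to *channels*. In the *main channel*, each $p\in X_{k+1}$ generates a leaf centred at $p+g_0$. Each input $(j,i)$ of $\Phi'$ also has a channel, in which each $p\in X_j$ generates a leaf centred at $p+g+h_i'$. The fixed vectors $g_0,g$ come from the following construction.

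**Stencils.** For each channel and track, we build gates called *stencils*. The exact value of one stencil is the set of positions of all sites on that track. For each bit of the address code, another stencil gives the sites at which that bit is $1$.

Each of these sets of addresses is either empty or obtained by fixing some binary digits. Starting from the marker, process the digits in turn. For a digit of weight $2^\nu$, use two chains of $2^\nu$ copies. The first has displacements $(0,R)$. The second has displacements $(R,R)$ for a digit of $u_1$, and $(0,2R)$ for a digit of $u_2$. Take the union, with displacement $(0,R)$, of the chains corresponding to the permitted values of the digit.

Finish with a copy of displacement $(0,R)$. A gate can then use a stencil without displacement, by reading its predecessor. The result is the required set, with a translation that does not depend on the set of addresses. This defines $g_0$.

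For channel $(j,i)$, precede this construction by $4m'E'Q$ copies. Of these, $iE'Q$ have displacement $(R,R)$ and the others $(0,R)$. This defines $g$.

Let $r=\beta'$ for the main channel and $r=G'$ for the others. Each gate transmits influence over distance at most $3R$. Hence a whole stencil construction transmits influence over primed distance at most $r/10$, and in particular $\|g_0\|'\le\beta'/10$ and $\|g\|'\le G'/10$.

Every intermediate exact value has the form $X_j+S$, where $S$ is a translate of $R$ times a set of addresses from one track. It has no double points if $\operatorname{dbl}'X_j=\emptyset$. By locality we obtain the following for a channel with marker $j$ and any fault set $F$.

> **(S)** If $z\notin B'(F\cup\operatorname{dbl}'X_j,\,r/4)$, then in $B(z,10R)$ the computed upper values of the channel's stencils and their predecessors are exact, and distinct sites on one track are more than $2$ apart.

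**Registers and ports.** Each main-channel site has $wN^{o(1)}$ bits of memory, grouped into registers. For each track and memory bit, $\Psi$ has a filter anchored on the stencil of that track. It is intended to contain the sites at which the bit is $1$.

A site at $z$ *sees* the sites at $\tilde z$ with $z-\tilde z\in[-R,R+1)\times[R,2R)$. A *port* consists of a channel, a track and a vector $d\in\mathbb I\cap([-R,R]\times[R,2R))$. Through a port, a filter at $z$ applies all probes with displacement $d$ to the stencils and memory nodes of that channel and track.

If $z-d-W$ contains exactly one site of that channel and track, the probes reveal the code of its relative position, the code of its address, and its memory. (Note that $W=W_1\cup W_2$.) If it contains none, they return zeros. A filter reads its own address from the stencils in the same way.

**Threads.** A main-channel site is a *station* if $T\mid u_2$ and its primed distance from the boundary of its leaf is at least $5J'$. It *serves* the gates $a$ of $\Phi'$ with $a\equiv u_1\pmod Q$. We denote a station by its position $e$. For a fixed gate and leaf, the windows $e+W'$ of the serving stations tile the leaf away from its boundary.

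For each gate it serves, a station with address $u$ has the following threads in its leaf:

- a *storage thread* at the addresses $u+(0,s)$, $0\le s<3J'T$;
- for each argument, two *fetch threads* at the addresses $u-(s,s)$ and $u-(-s,s)$, $0\le s<T$.

A thread has one word register at each of its sites. A site lies on at most $(3J'+4)w$ threads, which its address determines. Each site also has a one-bit *flag*.

The rules are as follows, with words and displacements at level $k+1$.

**(R1)** Consider a fetch register for an argument $X_b+d$ of station $e$. It is the OR of the preceding register of its thread, if any, and the following words.

- If $b$ is a gate: $\operatorname{sh}_{\tilde e+d-e}$ applied to each storage register for $b$ that the site sees and whose station $\tilde e$ satisfies $\|\tilde e+d-e\|'<2$.
- If $b$ is an input: $\overline{c+d-e}$ for each leaf of channel $b$ that the site sees and whose centre $c$ satisfies $c+d-e\in K'$.

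**(R2)** The first storage register for $a$ is $\operatorname{ev}_a(I_1,I_2)$, where $I_i$ is the OR of the two fetch registers for argument $i$ at the station.

**(R3)** Every later storage register copies its predecessor.

**(R4)** The flag at $u$ is on if a flag is on at one of $u-(s,1)$, $s\in\{-1,0,1\}$, in the same leaf. It is also on if a storage thread of an output gate ends at $u$ with a nonzero word.

Implement these rules as ORs over all ports and pairs of register numbers. In each term, a circuit $[\phi]$ uses only addresses and relative position to compute the parameters of the operation. It returns $\mathbf 0$, and so switches the term off, if the operation is not prescribed. Terms reading an input channel $b$ are also switched off, using only the site's own address, unless the thread has argument $b$.

All these functions $\phi$ are computable in time $(m')^{O(1)}$. We use their Turing-machine tableau circuits, so the total depth is $N^{o(1)}<H$.

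Finally, the outputs of $\Psi$ are the copies of all flag nodes with all displacements in $\mathbb I\cap([0,R)\times[R,2R))$.

### 4.2 Simulation

Fix sets $F$ and $\Pi_j^\pm$ for $j\in\mathcal J_k$. For the four new markers, let $\Pi_j^+$ and $\Pi_j^-$ be the computed upper and lower values of (3), with faults $F$. Put $\Delta_j=F\cup\operatorname{dbl}'\Pi_j^+$. For $j\in\mathcal J_{k+1}$ define
$$\Pi_j^{+\prime}=(\Pi_j^++g)\cup B'(\Delta_j,G'),\qquad \Pi_j^{-\prime}=(\Pi_j^-+g)\setminus B'(F,G'). \tag{4}$$
Also define
$$D'=B'(\Delta_{k+1},\beta')\ \cup\ \big(\mathbb L\setminus B'(\Pi^-_{k+1}+g_0,\,H'/4)\big). \tag{5}$$
Thus a fault at the next level comes from a fault at this level, a collision of main leaves, or a gap between them.

**Lemma 3.** *Let $Y$ be an upper (lower) solution of $\Phi'$ with faults $D'$ and inputs $\Pi_j^{\pm\prime}+h_i'$. Then $\Psi$ has an upper (lower) solution $X$ with faults $F$ and inputs $\Pi_j^\pm$, such that the corresponding statement below holds for all $z\notin D'$.*

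*(+) If $z\in O(X)$, then $O(Y)$ has a point in $B'(z,2H')$ at least one primed time unit before $z$.*

*(−) If $O(Y)$ meets $z-(0,4J')+W'$, in primed coordinates, then $O(X)$ meets $z+W$.*

*Proof.* All gates other than the memory nodes are computed.

*Upper case.* Put $Z=B'(\Delta_{k+1},\beta'/4)$ and $Z_1=B'(\Delta_{k+1},\beta'/2)$. Assign memory to the sites of all main leaves generated by $\Pi^+_{k+1}$ as follows.

- At sites in $Z_1$, all bits are $1$.
- At any other station $e$, the first storage register for $a$ is $\langle Y_a\rangle_e$.
- At sites in $B'(\Delta_j,G'/2)$, fetch registers for the inputs $(j,i)$ are all ones.
- Everything else is given by (R3), then (R1) and (R4).

Let each memory node consist of $Z$ together with the sites on its track at which its bit is $1$.

We check (2) at a point $z\notin Z$ of the half-plane. By (S), the anchor is exact and not blurred, so we may assume that $z$ is a site on the relevant track. We may also assume $z\notin Z_1$.

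By (S), the site's own address and all main-channel ports are then read correctly, without blurring. So are the ports of channel $(j,i)$, unless $z\in B'(\Delta_j,G'/2)$, in which case the fetch registers they affect are already all ones. Only (R2) remains to be checked, at a station $e=z$.

If $e\in B'(\Delta_{k+1},3\beta'/4)$, then $e+W'$ lies in $D'$ and in the half-plane. So $\langle Y_a\rangle_e$ is all ones.

Otherwise, none of the threads feeding $e$ meets $Z_1$, since they lie in $B'(e,10J')$. Each $I_i$ is then an OR of reports, with one exception: the argument may be an input with marker $j$ whose fetch thread meets $B'(\Delta_j,G'/2)$. In that case the argument contains $e+W'$, by (4) and $4m'E'+10J'<G'/2$. Lemma 1(a) gives
$$\operatorname{ev}_a(I_1,I_2)\le\langle\Gamma_a^+(Y)\rangle_e\le\langle Y_a\rangle_e .$$
So $X$ is an upper solution.

If $z\in O(X)\setminus D'$, there is an earlier flagged site within distance $2R$ of $z$, and its leaf avoids $Z_1$. Tracing (R4) backwards leads to the end of a storage thread carrying $\langle Y_a\rangle_e\neq\mathbf 0$ for an output $a$. Since that thread lasts almost $3J'$ primed units, (+) follows.

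*Lower case.* Call a main leaf *intact* if its generator lies in $\Pi^-_{k+1}\setminus B'(F,\beta'/2)$. The sites of an intact leaf avoid $F$ and are present in the computed stencils. By (4), the same holds for the leaves of any input channel $b$ whose centres lie in $Y_b$.

On intact leaves, let the first storage registers be $\langle Y_a\rangle_e$. Define the remaining memory by (R3), (R1) and (R4), using only the leaves just described. Each memory node consists of the intact sites at which its bit is $1$. Extra points in a port can only increase the output of a monotone circuit, so again only (R2) needs checking.

Let $e$ be a station in the half-plane with $\langle Y_a\rangle_e\ne\mathbf 0$. Then $e+W'$ contains a point outside $D'$. By (5), some intact leaf has its centre within primed distance $H'/4+1$ of $e$. Let $y\in(Y_b+d)\cap(e+K')$, for an argument $Y_b+d$ of $a$.

If $b$ is an input, then $e$ sees the leaf centred at $y-d$, so it fetches $\overline{y-e}$.

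If $b$ is a gate, the intact leaf just found has a station $\tilde e$ serving $b$ with $y-d\in\tilde e+W'$. In primed coordinates,
$$|e_1-\tilde e_1|<3J'+2,\qquad J'-2<e_2-\tilde e_2<2J'+2 .$$
During the last primed time unit before $e$, the two fetch threads sweep almost $4J'$ units on either side of $e$. One of them therefore sees the storage thread of $\tilde e$. By Lemma 1(c), it fetches at least $\overline{y-e}$.

Lemma 1(b) now gives $\operatorname{ev}_a(I_1,I_2)\ge\langle\Gamma_a(Y)\rangle_e\ge\langle Y_a\rangle_e$. So $X$ is a lower solution.

For (−), take an intact leaf centred in $B'(z,H'/4)$. One of its stations stores the given point of $O(Y)$. That thread ends at least $J'-1$ primed time units before $z$, and within one primed space unit of it. By (R4), all sites of this leaf in $B(z,3R)$ are flagged. Their output translates fill a coset of $\mathbb I$ near $z$, and hence meet $z+W$. ∎

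## 5. Closing the recursion

**Lemma 4.** *For large $n$ there are networks $\Phi_k,\Psi_k$, $k\ge0$, such that $\Psi_k$ is obtained from $\Phi_{k+1}$ by Section 4, $\Phi_k$ is obtained from $\Psi_k$ by Section 3, and $\Phi_k$ has at most $N_k^{0.1}$ nodes.*

*Proof.* We first count nodes. There are $N^{o(1)}$ channels, $(H')^2$ tracks and at most $(H')^4N^{o(1)}$ ports. So $\Psi$ has at most $Q(H')^3N^{o(1)}$ unions and intersections. It has at most $w(H')^2N^{o(1)}$ filters, each with at most $w^2(H')^4N^{o(1)}$ probes and gates per layer. Section 3 multiplies these counts by at most $HN^{o(1)}$. Therefore
$$|\Phi|\le(Q+w^3)(H')^7N^{o(1)}\le N^{0.1},\qquad (N')^{0.1}\le N^{0.119}\le wQ .$$
Thus the size bound reproduces itself.

Next, let $\mathcal P$ be any program. Let $\Phi'$ have the prescribed inputs, numbered first. Obtain its gate number $a$ by running $\mathcal P(n,k+1,a)$ for $m'$ steps, treating a missing or invalid answer as an empty union. Sections 4 and 3 then produce a network $\Phi_k[\mathcal P]$.

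There is a single algorithm $\mathcal A(\mathcal P,n,k,a)$ that prints gate $a$ of $\Phi_k[\mathcal P]$ in time polynomial in $|\mathcal P|+\log N_k$. Indeed, the parameters of Section 2.1 are computable in that time, because their binary logarithms come from rounding algebraic numbers of bounded degree. The nodes form a bounded number of regular arrays, built from chains, sorting layers, balanced OR trees and tableau circuits. Number each array in mixed radix. The arguments of a node are then found by arithmetic on its $O(\log N_k)$-bit indices. The algorithm never runs $\mathcal P$; it only copies the text of $\mathcal P$ into the constants of tableau circuits.

Kleene's recursion theorem provides a program $\mathcal P$ that first writes down its own text and then runs $\mathcal A(\mathcal P,n,k,a)$. This program does not depend on $n$. Its running time is polynomial in $\log N_k$, hence at most $m_k$ for all $k$ once $n$ is large. The time limit is therefore never reached, and $\Phi_k=\Phi_k[\mathcal P]$ has the required properties. ∎

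## 6. The automaton

In this section we work at level $0$. One step of the PCA lasts $J$ time units. So every displacement of $\Phi_0$ advances exactly one step, and each of $W,K$ lies in a single row. Put $\delta=1/m$.

A set $S\subset\mathbb Z$ is a *Sidon set* if $|S\cap(S+x)|\le1$ for all $x\ne0$. The greedy algorithm gives one of size $M$ in $[0,M^3]$. Hence there is a Sidon set in $[0,N^{0.31}]$ that is the disjoint union of the following sets:

- $S_*$, of size $\log_2(N/m)$;
- $S_j$, of size $\lceil\log_2(1/\rho_j)\rceil$, for each $j\in\mathcal J_0$;
- $S_{a,i}$, of size $m^3$, for each gate $a$ of $\Phi_0$ and each bit $i$ of a word.

From a configuration $\eta_{t-1}$ we read the following data.

- The word $\operatorname{rd}_a(x,t-1)$ has $i$-th bit $1$ if a strict majority of the spins in $x+S_{a,i}$ are $1$.
- The set $M_j$ consists of the points $(x,t-1)$ such that $\eta_{t-1}\equiv1$ on $x+S_j$.
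- The point $e=(x,t)$ is a *pin* if $\eta_{t-1}\equiv1$ on $x+S_*$.

At a pin $e$, form a word $I$ for each argument $X_b+d$ of each gate. If $b$ is a gate, $I$ is the OR of $\operatorname{sh}_{\tilde e+d-e}\operatorname{rd}_b(\tilde e)$ over $\|\tilde e+d-e\|<2$. If $b$ is the input $(j,i)$, it is the OR of $\overline{y-e}$ over $y\in(M_j+h_i+d)\cap(e+K)$.

The pin $(x,t)$ *enables* the sites of $x+S_{a,i}$ whenever the $i$-th bit of $\operatorname{ev}_a(I_1,I_2)$ is $1$. **Define $f(\theta_y\eta_{t-1})=1$ if the site $y$ is enabled, and $-1$ otherwise.** This function is local and increasing.

Fix a PCA satisfying (1). Take independent uniform variables $(U_{x,t})_{(x,t)\in\mathbb Z^2}$. Start $\eta^0,\eta^1$ at time $-1$, and let
$$\eta_t(x)=\mathbf 1\{U_{x,t}\le p(\theta_x\eta_{t-1})\},\qquad t\ge0.$$
Put $\xi^c=\mathbf 1\{U\le\frac12+c\delta\}$ and $\xi^\pm=\xi^{\pm3/2}$. Then $\eta^0\le\xi^+$ and $\eta^1\ge\xi^-$. At times $t\ge0$, we also have $\eta\ge\xi^{1/2}$ at enabled sites and $\eta\le\xi^{-1/2}$ at the others.

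Let $\Pi^\pm_{j,0}$ be the sets $M_j$ read from $\xi^\pm$ at all times. Call $e=(x,t)$ *bad* if one of the following holds.

1. There are two $\xi^+$-pins $(\tilde x,t)$ with $|\tilde x-x|\le N^{0.31}$.
2. On some $x+S_{a,i}$, the average of $\xi_t^{-1/2}$ exceeds $\frac12-\frac\delta4$, or the average of $\xi_t^{1/2}$ is at most $\frac12$.
3. There is no $\xi^-$-pin in $e-W$.

Let $D_0$ be the $4J$-neighbourhood of the bad points.

**Lemma 5.** *Let $Y$ be an upper (lower) solution of $\Phi_0$ with faults $D_0$ and inputs $\Pi_{j,0}^\pm+h_i$. The following hold at all times $t\ge-1$.*

*(+) In the upper case, $\eta^0$ satisfies $\operatorname{rd}_a(e)\le\langle Y_a\rangle_e$ for every $e$.*

*(−) In the lower case, $\eta^1$ satisfies $\operatorname{rd}_a(e)\ge\langle Y_a\rangle_e$ for every $\xi^-$-pin $e$.*

*Proof.* Both claims are trivial at time $-1$. We use induction on time.

(+) If $e=(x,t)$ is bad, the right side is all ones. Suppose $e$ is not bad and bit $i$ of $\operatorname{rd}_a(e)$ is $1$. Since condition 2 fails, at least two sites of $x+S_{a,i}$ are enabled. Since condition 1 fails, they are enabled by the same pin. By the Sidon property, this pin is $e$, and bit $i$ of $\operatorname{ev}_a(I_1,I_2)$ is $1$. By induction, each $I$ is at most an OR of reports, so Lemma 1(a) applies.

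(−) If $\langle Y_a\rangle_e\ne\mathbf 0$, there is no bad point within $4J-1$ of $e$. Let $y\in(Y_b+d)\cap(e+K)$. If $b$ is an input, then $I\ge\overline{y-e}$ directly. If $b$ is a gate, there is a $\xi^-$-pin $\tilde e\in y-d-W$, and the same inequality follows from induction and Lemma 1(c). By Lemma 1(b), the pin $e$ enables all the required sets. Since condition 2 fails, their majorities are $1$. ∎

## 7. The bootstrap

Starting from $D_0$ and $\Pi^\pm_{j,0}$, put $F_k=F(D_k)$ and $F_{-1}=\emptyset$. Define the new markers $\Pi^\pm_{j,k}$, the sets $\Pi^\pm_{j,k+1}$ and the set $D_{k+1}$ by (3), (4) and (5). All these sets are translation-equivariant functions of $U$ alone, and $\Pi^-_{j,k}\subset\Pi^+_{j,k}$.

Say that a random set has *range $r$* if membership of $z$ is determined by $U$ on $B(z,r)$. By induction, in level-$k$ units:

- $D_k$ has range $2\beta$;
- $\Pi^\pm_{j,k}$ has range $2G$ for $j\in\mathcal J_k$;
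- $F_k$ and the four new markers have range $4R$.

**Proposition 6.** *At every level $k$,*
$$\mathbb P\big(D_k\cap B(0,\beta)\neq\emptyset\big)\le N^{-\varepsilon/2}. \tag{6}$$

*Proof.* Let $P_j^\pm=\Pi^\pm_{j,b}$, where $b=b(j)$ is the first level at which marker $j$ is defined. Put
$$p_j^\pm=\mathbb P(0\in P_j^\pm),\qquad \kappa_j=\sup_{v\ne0}\mathbb P(\{0,v\}\subset P_j^+).$$
Together with (6), we prove by induction that, for $4k+29\le j\le4k+32$,
$$\big|\log(p_j^\pm/\rho_j)\big|\le2^{k+1}-1,\qquad \kappa_j\le\rho_j^{5/4}N_k^{-20}. \tag{7}$$
For these $j$ we have $\rho_j\le N_k^{-128}$ and $\log_2(1/\rho_j)\ge n2^k$. In particular, (7) implies $p_j^\pm=\rho_j^{1+o(1)}$.

*Level $0$.* Since $\delta\log N=o(1)$, a point is a $\xi^\pm$-pin with probability $(1+o(1))m/N$. Likewise $p_j^\pm/\rho_j\in[\frac12-o(1),1+o(1)]$ for $j\le32$. The Sidon property gives $\kappa_j\le2(p_j^+)^2$. This proves (7).

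The Sidon property also bounds the probability of condition 1 by $N^{0.62-2+o(1)}$. By Hoeffding's inequality, condition 2 has probability at most $Ne^{-m/8}$. For condition 3, choose at least $N/|S_*|^2$ positions with disjoint translates of $S_*$. This bounds its probability by $\exp(-m/(2n^2))$. A union bound over $N^{1+4\varepsilon+o(1)}$ points proves (6).

Now assume (6) and (7) up to level $k$.

*Step 1: uncorrected faults.* Cover $B(0,3R)$ by $9m^{16}$ balls of radius $\beta$. If $0\in F_k$, then $D_k$ meets $m+1$ of these balls whose centres are more than $8\beta$ apart. Such events are independent. Therefore
$$\mathbb P(0\in F_k)\le(9m^{16}N^{-\varepsilon/2})^{m+1}\le2^{-m}\le\rho_j^{10}\qquad(j\le4k+36). \tag{8}$$
The last inequality holds because $\log(1/\rho_j)=O(n2^k)=O(\log^4N)$.

*Step 2: new markers.* Fix $j$ as in (7) and write $\rho=\rho_j$. The set
$$A=\Pi^+_{j,k}\cup B(\operatorname{dbl}\Pi^+_{j,k},E)$$
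has range $3G$, and
$$P^+_{j+4}=\big((A+(0,R))\cap(A+(R,R))\big)\cup F_k .$$

By (4), $A$ is contained in the union of a fixed translate of $P_j^+$ and $B(\operatorname{dbl}P_j^+\cup F_{k-1},2G)$. By (7) and (8), the latter set contains a given point with probability at most
$$N^4\kappa_j+N^2\rho^{10}\le\zeta:=2N^{-16}\rho^{5/4}.$$
So $A$ contains a given point with probability at most $p_j^++\zeta$, and two given points with probability at most $3\zeta$. Similarly, $\Pi^-_{j,k}$ contains a given point with probability at least $p_j^--\zeta$. Since $R>12G$, independence and (8) give
$$(p_j^--\zeta)^2-\rho^{20}\le p^-_{j+4}\le p^+_{j+4}\le(p_j^++\zeta)^2+\rho^{20}.$$
Thus the logarithmic error at most doubles, up to an additive $o(1)$. This proves the first part of (7) at level $k+1$.

For the second part, put $h=(R,0)$ and consider the event $\{0,h,v,v+h\}\subset A$, with $v\ne0$. We may assume $v_1\ge0$. If $\|v\|\le R/2$, the events for the pairs $\{0,v\}$ and $\{h,v+h\}$ are independent. Otherwise, the events for the three points $0,h,v+h$ are independent. Hence
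$$\kappa_{j+4}\le9\zeta^2+(p_j^++\zeta)^3+2\rho^{20}\le 40N^{-32}\rho_{j+4}^{5/4}\le\rho_{j+4}^{5/4}(N')^{-20}.$$

*Step 3: collisions and gaps.* Now let $j=k+1$ and $b=b(j)$. We know that $p_j^\pm=\rho_j^{1+o(1)}$. There is a set $V$ of nonzero displacements such that membership of $0$ and of $v\ne0$ in $P_j^\pm$ are independent for $v\notin V$, and
$$\sum_{v\in V}\mathbb P(\{0,v\}\subset P_j^+)\le\rho_j^{5/4}. \tag{9}$$
For $j\le32$, this follows from $|V|\le|S_j|^2$ and $\kappa_j\le2(p_j^+)^2$. For larger $j$, it follows from $|V|\le N_b^2$ and (7).

The ball $\mathcal B=B'(0,4\beta')$ has $(N')^{1+4\varepsilon+o(1)}$ points. By (9),
$$\mathbb P(\operatorname{dbl}'P_j^+\cap\mathcal B\ne\emptyset)\le|\mathcal B|\big(\rho_j^{5/4}+(N')^{1+o(1)}\rho_j^2\big)=(N')^{-2\varepsilon+o(1)}.$$

The number of points of $P_j^-$ in a primed square of side $H'/8$ has mean $(N')^{\varepsilon+o(1)}$. By (9), its variance is at most twice its mean. Cover $\mathcal B$ by $(N')^{o(1)}$ such squares. By Chebyshev's inequality, the probability that one of them is empty is at most $(N')^{-\varepsilon+o(1)}$.

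By (8), the probability that $F_b\cup\dots\cup F_k$ meets $\mathcal B$ is at most $1/N'$.

Suppose none of these events occurs. The operations (4) leading from $P_j^\pm$ to $\Pi^\pm_{j,k}$ act over a total primed distance less than $1$. In $B'(0,3\beta')$ they therefore only translate these sets. By (5), $D_{k+1}$ then misses $B'(0,\beta')$. This proves (6) at level $k+1$. ∎

## 8. Proof of the theorem

Take $n$ large enough for all the preceding estimates and for $\delta=1/m_0<\delta_0$. Let $\mathcal E$ be the event that, for some output $a$ of $\Phi_0$ and some $|x|\le\ell_0$, the word $\operatorname{rd}_a$ read at $x$ is nonzero.

Fix $t\ge0$ and let $z$ be the space-time point $(0,t)$. Let $\mathcal G$ be the event that, for every $k$, the set $D_k$ misses the level-$k$ ball of radius $R_k$ around $z$. By Proposition 6,
$$\mathbb P(\mathcal G^c)\le\sum_{k\ge0}m_k^{16}N_k^{-\varepsilon/2}\le\tfrac1{10}.$$
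Choose a level $L\ge1$ with $\tau_L>t$, and assume that $\mathcal G$ occurs.

**The process started from zeros.** Give $\Phi_L$ the inputs $\Pi^+_{j,L}+h_i$, and assign the half-plane of nonnegative times to every gate. This is an upper solution. Lemmas 3 and 2, applied alternately, give upper solutions $X^k$ of $\Psi_k$ and $Y^k$ of $\Phi_k$ for all $k<L$.

Suppose $\eta^0_t\in\mathcal E$. By Lemma 5, $O(Y^0)$ has a point $z_0$ at time $t$, within level-$0$ distance $2$ of $z$.

Suppose inductively that $z_k\in O(Y^k)$ is within level-$k$ distance $3H_k$ of $z$. On $\mathcal G$, it lies outside $B(D_k,\sigma_k)$ and outside $D_{k+1}$. Lemma 2 gives $z_k\in O(X^k)$. Lemma 3 then gives a point $z_{k+1}\in O(Y^{k+1})$, at least $\tau_{k+1}$ steps earlier and within level-$(k+1)$ distance $3H_{k+1}$ of $z$.

The point $z_L$ therefore has negative time, which contradicts the choice of the solution at level $L$. Hence $\eta_t^0\notin\mathcal E$.

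**The process started from ones.** Give $\Phi_L$ the inputs $\Pi^-_{j,L}+h_i$, and assign the half-plane of negative times to every gate. This is a lower solution, and we obtain lower solutions $X^k,Y^k$ as before.

Let $z_0=z$, and let $z_{k+1}$ be $z_k$ moved $4J_{k+1}\tau_{k+1}$ steps into the past. Then $O(Y^L)$ meets the level-$L$ window $z_L+W$. On $\mathcal G$, Lemmas 3 and 2 show by downward induction that $O(Y^k)$ meets the level-$k$ window $z_k+W$ for every $k$.

In particular, some output $a$ of $\Phi_0$ has a point $y\in Y^0_a\cap(z+W)$. This point is not bad, so there is a $\xi^-$-pin $e\in y-W$. Lemma 5 gives $\operatorname{rd}_a(e)\ne\mathbf 0$. Hence $\eta^1_t\in\mathcal E$.

This proves the two probability bounds. Weak limit points of the Cesàro averages of the laws of $\eta^0_t$ and $\eta^1_t$ are stationary and translation invariant, and they assign different probabilities to $\mathcal E$. ∎
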